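\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{model}{Polynomial Model Theorem}
\newtheorem*{shortcurve}{Polynomial Short Curve Theorem}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathsf P}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\epsilon}
\newcommand{\tg}{\tilde\gamma}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Polynomial models for doubly degenerate Kleinian surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ending laminations of a doubly degenerate hyperbolic 3-manifold describe its geometry with errors polynomial in the Euler characteristic of the surface. We obtain a Lipschitz model, a quasi-isometric model for the thick part of the universal cover, and a two-sided formula for the lengths of short geodesics.
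\end{abstract}
\maketitle

\section{Introduction}

How accurately do the ends of a hyperbolic 3-manifold describe its geometry, and how does the accuracy depend on the topology? Minsky's Lipschitz Model Theorem \cite{Min} builds a manifold from the end invariants of a Kleinian surface group $\rho:\pi_1(S)\to\mathrm{PSL}_2(\mathbb C)$ and maps it to $N=\HH/\rho(\pi_1S)$ with a Lipschitz constant depending only on $S$. Brock, Canary and Minsky \cite{BCM} made the map a bilipschitz homeomorphism. Other approaches are due to Bowditch \cite{Bo}, Rees \cite{Re} and Soma \cite{So}. The constants in \cite{Min,BCM} come from compactness arguments, which give no bound in terms of $S$.

Some consequences of the model have since been proved with polynomial errors. Futer and Schleimer \cite{FS} estimate cusp areas by distances in an arc complex. Aougab, Patel and Taylor \cite{APT} compare electric distance in $N$ with distance in the curve graph. Viaggi \cite{Vi} shows that a large projection to a non-annular subsurface forces its boundary to be short. As far as we know, no effective constants were available for a model itself. We give polynomial ones, in both directions, for doubly degenerate groups. These include the fiber group of every hyperbolic mapping torus.

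Throughout, $S$ is a compact oriented surface with $\chi(S)<0$, other than a pair of pants, and
\[ n=|\chi(S)|+1 .\]
The representation $\rho$ is discrete and faithful, its parabolics are exactly the peripheral elements, and both ends are degenerate, with ending laminations $\nu=(\nu_-,\nu_+)$.

\subsubsection*{Structure of the model}
We replace Minsky's hierarchy by an \emph{admissible} path in the pants graph, chosen using intersection numbers with $\nu_\pm$ (\S\ref{paths}). His construction turns the path into a manifold $M_\nu\cong\operatorname{int}(S)\times\mathbb R$. It consists of standard blocks, one for each elementary move, and tubes around the curves of the path.

Each curve $\gamma$ has a \emph{height} $h(\gamma)$, which is essentially the distance from $\nu_-$ to $\nu_+$ in the arc graphs on the two sides of $\gamma$. Its \emph{meridian length} $m(\gamma)$ is $h(\gamma)$ plus the relative twisting of $\nu_\pm$ about $\gamma$ (\S\ref{arcs}).

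Cut each pair of pants of the path into two hexagons, and let $V$ be the set of their lifts to $\tilde S$. In \S\ref{metric} we give $V$ an invariant metric $d_\nu$. It is the largest metric in which adjacent hexagons are close, hexagons along a curve $\gamma$ are as close as they would be on a hyperbolic tube with meridian $m(\gamma)$, and a form of the Margulis lemma holds. None of these constructions uses $\rho$.

\begin{model}
There is an absolute constant $A$ such that the following hold with $K=n^A$, for every $S$, every doubly degenerate $\rho$ and every admissible path.
\begin{enumerate}
\item Every curve of the path has length at most $K$ in $N$.
\item There is a proper degree $1$ map $\Phi:M_\nu\to N$ which induces $\rho$ and is $K$-Lipschitz on each block. If $\gamma$ is peripheral or $m(\gamma)\ge K$, then $\Phi$ maps the tubes around $\gamma$ into an embedded cusp or tube in $N$, and maps the rest of $M_\nu$ outside its interior.
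\item There is a $\rho$-equivariant map $F:V\to\HH$, whose image is $K$-dense in the thick part, such that
\[ K^{-1}d_\nu(x,y)-K\le d(Fx,Fy)\le K\,d_\nu(x,y). \]
\end{enumerate}
\end{model}

By (3), the length of every closed geodesic of $N$, simple or not, is within a factor $K$ of its stable translation length on $(V,d_\nu)$.

\subsubsection*{Length bounds}
For simple curves we also obtain a closed formula. It is a polynomial form of Minsky's Short Curve Theorem and of its two-sided refinement in \cite{BCM}, with arc graph distances in place of sums over subsurfaces.

\begin{shortcurve}
With $K$ as above, every essential nonperipheral simple closed curve $\gamma$ satisfies
\[ K^{-1}\frac{h(\gamma)}{m(\gamma)^2}\le\min\{\ell_\rho(\gamma),1\}\le K\frac{h(\gamma)}{m(\gamma)^2}. \]
\end{shortcurve}

The constant cannot be independent of $S$, since (1) would fail in finite covers of a closed fibered manifold with large injectivity radius. We have not optimized $A$. In two respects the results fall short of a full polynomial version of \cite{BCM}. We do not treat geometrically finite ends or accidental parabolics, and (3) gives a quasi-isometry rather than a bilipschitz homeomorphism.

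\subsection{Outline of the proofs}
The proofs use neither hierarchies nor the Ending Lamination Theorem.

\subsubsection*{Upper bounds}
Each curve $c$ of the path is, for some weighting of $\nu_-$ and $\nu_+$, not much longer than any curve that crosses it. If $c$ were long in $N$, a recurrence argument would produce a much shorter crossing curve (\S\ref{upper}). This rests on a polynomial form of Thurston's efficiency of pleated surfaces \cite{Th}. Viaggi \cite{Vi} proved a different effective efficiency theorem, also by recurrence.

\subsubsection*{Tubes}
Each arc leaving $\gamma$ has a position on the boundary of the tube around $\gamma$, and the position is a Lipschitz function on the arc graph (\S\ref{positions}). Counting short arcs gives a converse (\S\ref{counting}). Both steps adapt the treatment of cusps in \cite{FS}.

\subsubsection*{Lower bounds}
We build $\Phi$ in \S\ref{map}, following the plan of \cite[\S10]{Min}. Since it has degree 1, any path in $\HH$ is covered by a connected subset of $\tilde M_\nu$. We bound the diameter of this subset by counting loops of length $O(\log n)$, of which there are only polynomially many at a point (\S\ref{lower}). Such counts appear in \cite{APT}. The plan of comparing universal covers by a quasi-isometry, starting from a degree 1 map, follows Bowditch \cite{Bo}.

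\section{Hyperbolic constructions}

\subsection{Conventions}
The symbol $\PP$ denotes a positive quantity bounded by an absolute power of $n$. The exponent may change at each occurrence, and may depend on exponents in the hypotheses or chosen earlier. The same applies to constants in $O(\cdot)$. A set is \emph{$\PP$-connected} if any two of its points are joined inside it by steps of size at most $\PP$. If such a set is covered by $k$ balls of radius $\PP$, its diameter is at most $k\PP$.

The group $G=\pi_1(S)$ acts on $\HH$ through $\rho$. Commuting nontrivial elements lie in a common maximal cyclic subgroup, and these subgroups are malnormal. A \emph{curve} is an essential nonperipheral simple closed curve, and a \emph{peripheral curve} is a component of $\partial S$. We write $\ell=\ell_\rho$. Given a lift $\tg$, we also write $\gamma$ for a generator of its stabilizer.

A point is \emph{$\eta$-thick} if no nontrivial element moves it less than $\eta$. Fix a small absolute $\ep>0$, below the Margulis constants in dimensions 2 and 3. In a hyperbolic surface, the \emph{$\ep$-collar} of $\gamma$ is the set where $\gamma$ has displacement at most $\ep$. A simple geodesic that enters it equals $\gamma$, crosses $\gamma$, spirals onto $\gamma$, or runs out the cusp.

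A lamination made of curves and finitely many leaves, which spiral on them or run out cusps, is realized by a pleated surface $f:\Sigma\to N$ \cite{CEG}. We always spin to the left, and we also write $f$ for the equivariant 1-Lipschitz lift $\tilde\Sigma\to\HH$.

Choose transverse measures $\mu_\pm$ on $\nu_\pm$. We use two facts about them.
\begin{itemize}
\item[(E1)] The laminations $\nu_\pm$ are distinct, minimal and filling. If all projective limits of a sequence of curves are supported on $\nu_\pm$, their geodesics exit the corresponding end (Thurston, Bonahon; see \cite[\S2]{Min}).
\item[(E2)] If weighted curves $w_j\alpha_j$ converge to $\mu_\pm$, then $w_j\ell(\alpha_j)\to0$ \cite{Br}. Hence $\ell(\alpha_j)/i(\alpha_j,\gamma)\to0$ for each curve $\gamma$.
\end{itemize}
We also use the following standard property of $\HH$.
\begin{itemize}
\item[(H)] The geodesic joining the ends of a path of length $R$ lies within $O(\log(2+R))$ of the path.
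\end{itemize}

\begin{lemma}\label{disp}
\begin{enumerate}
\item[(a)] A $1/\PP$-thick point of $\tilde\Sigma$ is moved $O(\log n)$ by two noncommuting elements.
\item[(b)] If $y\in\HH$ is moved $O(\log n)$ by two noncommuting elements, then $y$ is $1/\PP$-thick, and at most $\PP$ elements move it $O(\log n)$. In particular pleated surfaces map $1/\PP$-thick points to $1/\PP$-thick points.
\item[(c)] There is an absolute $C_0$ such that, if noncommuting $g,h$ move both $y$ and $y'$ at most $D$, then $d(y,y')\le C_0(1+D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\ep$-thick points this is an area estimate \cite[\S2]{Vi}, and a $1/\PP$-thick point is within $O(\log n)$ of one.

(b) Let $g,h$ be the two elements, and suppose $k\ne1$ moves $y$ at most $\eta$. By pigeonholing rotation angles, some nontrivial power $k'$ has displacement at $y$ and complex length both $O(\sqrt\eta)$. It moves $gy$ and $hy$ at most $\PP\sqrt\eta$. If this is less than $\ep$, then $k'$ commutes with $g^{-1}k'g$ and $h^{-1}k'h$, hence with $g$ and $h$, which is impossible. The count follows by comparing volumes.

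(c) If $[y,y']$ is much longer than $1+D$, then $g$ and $h$ move the points of its middle half by translations along it, up to a very small error. So $k=[g,h]$, $gkg^{-1}$ and $hkh^{-1}$ move the midpoint less than $\ep$. We get a contradiction as in (b).
\end{proof}

\subsection{Tubes}
Let $\ep_1=n^{-A_1}$, where the large constant $A_1$ will be fixed in Lemma \ref{penetration}. Call $\gamma$ \emph{short} if it is peripheral or $\ell(\gamma)<\ep_1$. Until that lemma, estimates for short curves do not depend on $A_1$. For short $\gamma$ put
\[ T=T(\tg)=\{y\in\HH: d(y,\gamma y)\le\ep\}. \]
These convex sets are pairwise disjoint. The \emph{depth} of a point is its distance from $\HH\setminus T$, and $|p-q|$ denotes distance in the flat metric of $\partial T$. For any curve let $\lambda$ be its complex length, with $|\Im\lambda|\le\pi$, and put $\omega=2\pi i/\lambda$. For peripheral curves put $\omega=\infty$.

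\begin{lemma}\label{tubes}
Let $\gamma$ be short.
\begin{enumerate}
\item[(a)] A point of $T$ of depth $R$ is moved $O(e^{-R})$ by $\gamma$, so $1/\PP$-thick points have depth $O(\log n)$. A point moved at most $\eta\le\ep$ by $\gamma$ has depth at least $\frac12\log(1/\eta)-O(\log n)$.
\item[(b)] If $\gamma$ is not peripheral, $\partial T$ is uniformly bilipschitz to $\mathbb C/\omega\mathbb Z$, with $\gamma$ acting by $z\mapsto z+1$. Moreover $\Im\omega\ge1/\PP$.
\item[(c)] For $p,q\in\partial T$, up to absolute factors,
\[ 1+d(p,q)\asymp\log(2+|p-q|)+|p-q|/|\omega| .\]
\end{enumerate}
\end{lemma}

\begin{proof}
For horoballs this is immediate. Otherwise let $r$ be the radius of $T$. In a pleated surface realizing $\gamma$, take $z$ on the boundary of the $\ep$-collar. Then $f(z)$ lies in $T$ and is $1/\PP$-thick. Some power of $\gamma$ has complex length $O(\sqrt\ell)$, and so moves $f(z)$ by $O(\sqrt\ell\,e^r)$. Hence $r\ge\frac12\log(1/\ell)-O(\log n)$.

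At distance $s$ from the axis, the displacement $d$ of $\gamma$ satisfies
\[ \sinh^2(d/2)=\sinh^2(\ell/2)+|\sinh(\lambda/2)|^2\sinh^2s .\]
This gives $|\lambda|e^r\asymp1$ and (a). The description of $\partial T$ and (c) follow in cylindrical coordinates. Finally, $\Im\omega$ is comparable to the area of $\partial T/\gamma$. This is at least the area of the parallel torus through the $1/\PP$-thick point $f(z)$.
\end{proof}

If $\gamma$ is not short, we let $T=\partial T$ be its axis and $|p-q|$ the distance along it. In both cases \emph{projection} means nearest point projection to $\partial T$. We record two facts.
\begin{itemize}
\item[(P1)] For distinct lifts $\tg,\tg'$, the projection of $T(\tg')$ to $\partial T(\tg)$ has diameter $O(1+\ell(\gamma))$. Otherwise the two sets would stay within distance 1 along a long segment, contradicting Lemma \ref{disp}(c).
\item[(P2)] A path of length $\PP$ that stays at depth $O(\log n)$ has projection of $|\cdot|$-diameter at most $\PP$. For short $\gamma$, apply Lemma \ref{tubes}(c) to its unit subsegments.
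\end{itemize}

\section{Paths of pants decompositions}\label{paths}

Fix a complete finite-area hyperbolic metric on $\operatorname{int}(S)$, and represent curves and laminations by geodesics. For a closed loop $c$ put
\[ \|c\|_t=e^t\,i(c,\mu_+)+e^{-t}\,i(c,\mu_-). \]
Only finitely many curves have norm below any given bound. A curve $c$ is \emph{$Q$-good at time $t$} if $\|c\|_t\le Q\|\delta\|_t$ for every curve $\delta$ crossing $c$. There are curves crossing $c$ with $i(\delta,\mu_+)$ arbitrarily small, and likewise for $\mu_-$. So $c$ is $Q$-good only for a bounded set of times.

Let $Q_0=C_1n^2$, with $C_1$ given by the next lemma. An \emph{admissible path} is a sequence $(B_i)_{i\in\mathbb Z}$ of pants decompositions, consecutive ones differing by an elementary move, with the following property. There are nondecreasing times $t_i$, tending to $\pm\infty$ as $i\to\pm\infty$, such that each curve of $B_i$ is $Q_0$-good at all times in $[t_i,t_{i+1}]$. Thus each curve lies in only finitely many $B_i$.

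\begin{lemma}
Admissible paths exist, for an absolute constant $C_1$.
\end{lemma}

\begin{proof}
We use filtrations in the manner of Hatcher and Thurston \cite{HT}. Fix $t$. Choose curves $c_1,c_2,\dots$ so that $c_{j+1}$ has least norm among curves not homotopic into the possibly disconnected subsurface filled by $c_1,\dots,c_j$. After $O(n)$ steps they fill $S$. Every curve of norm less than $r$ is homotopic into the subsurface filled by those $c_j$ of norm less than $r$.

Let $\Gamma$ be a set of $O(n)$ curves containing the $c_j$, and regard their union as a graph. Let $Q\ge2$, and give each edge of each $c\in\Gamma$ a weight in $[\|c\|_t/Q,\|c\|_t]$. For generic weights, let $N_0\subset N_1\subset\cdots$ be nested regular neighborhoods, with $N_j$ containing the vertices and the $j$ lightest edges. Each step adds one handle. So the curves among the $\partial N_j$ form a pants decomposition.

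Let $r$ be the weight of the $j$th edge. The first $j$ edges lie on curves of norm at most $Qr$, so $\|\partial N_j\|_t=O(nQr)$. Every $c_i$ of norm less than $r$ lies in $N_{j-1}$. So a curve disjoint from $N_{j-1}$ is crossed only by curves of norm at least $r$. Hence the pants decomposition is $O(nQ)$-good.

Along a generic segment of weights, the order changes by transposing two edges of equal weight, say the $j$th and $(j+1)$st. Only $N_j$ changes. The change occurs in the part of $N_{j+1}\setminus N_{j-1}$ containing the two handles, for which there are finitely many possibilities up to homeomorphism. So the two decompositions are joined by elementary moves through curves which avoid $N_{j-1}$ and run boundedly often over each of the first $j+1$ edges. These curves are $O(nQ)$-good for the same reason as before.

Taking $Q=2$ gives a decomposition $B(t)$ that is $O(n)$-good at time $t$. Both $B(t)$ and $B(t+1)$ are $Q'$-good at time $t$, with $Q'=O(n)$. Include their curves in $\Gamma$ and take $Q=2Q'$. Give the edges of $B(t)$ nearly the least allowed weights, and all other edges nearly the greatest. Then each curve of $B(t)$ is completed before any curve crossing it is begun, so the resulting decomposition is $B(t)$. We obtain $B(t+1)$ in the same way. Thus the two are joined through $O(n^2)$-good decompositions. Concatenate over $t\in\mathbb Z$ and delete immediate repetitions.
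\end{proof}

Fix an admissible path. Let $t_\gamma$ be the time at which the two terms of $\|\gamma\|_t$ are equal. If $c$ crosses $\gamma$ and is $Q_0$-good at a time $t\ge t_\gamma$, then
\begin{equation}\label{type}
i(c,\mu_+)\le2Q_0\,i(\gamma,\mu_+).
\end{equation}
If $t\le t_\gamma$, the same holds with $\mu_-$.

\begin{lemma}\label{simple}
If a closed loop $g$ has $i(g,c)>0$, then some curve $\delta$ crossing $c$ satisfies $\|\delta\|_t\le4\|g\|_t$.
\end{lemma}

\begin{proof}
Collapse a spanning tree in the image of the geodesic $g$, obtaining an embedded rose. The group generated by its petals has no fixed point in the tree dual to $c$. So either some petal acts hyperbolically, or two petals $x,y$ have disjoint fixed sets and both $xy^{\pm1}$ are hyperbolic. One of these two products is simple. In either case we get a simple loop that crosses $c$ and traverses each edge at most four times.
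\end{proof}

\section{Complexes of arcs}\label{arcs}

\subsection{The graph of a tube}
Let $\tg$ be a lift of a curve, parametrized so that $\gamma$ translates by 1. An \emph{arc} at $\tg$ is a common perpendicular from $\tg$ to another lift, whose image in $S$ is simple and has interior disjoint from $\gamma$. Its foot has a coordinate $\phi(a)$. The order of the feet on each side does not depend on the metric.

Let $\cA^l$ be the graph of arcs on the left of $\tg$, two being adjacent if their images are disjoint or equal and $|\phi(a)-\phi(b)|\le1$. Define $\cA^r$ likewise. Note that $a$ is adjacent to $\gamma a$.

Suppose a lift of a curve, or of a leaf of $\nu_\pm$, crosses $\tg$. It determines a \emph{crossing} $(a,b)$, namely the left and right arcs ending on the lifts of $\gamma$ that it meets just before and after $\tg$. Two crossings of the same curve or lamination are adjacent or equal on both sides, after one is translated by a power of $\gamma$. Let $\cA=\cA(\tg)$ be $\cA^l\cup\cA^r$ together with an edge for each crossing of $\nu_+$ or $\nu_-$. Choose crossings $(a_\pm,b_\pm)$ of $\nu_\pm$ and set
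\begin{align*}
h(\gamma)&=1+d_{\cA^l/\gamma}(a_-,a_+)+d_{\cA^r/\gamma}(b_-,b_+),\\
m(\gamma)&=h(\gamma)+\bigl|\phi(b_+)-\phi(a_+)-\phi(b_-)+\phi(a_-)\bigr|.
\end{align*}
Other choices change these numbers by bounded factors.

For peripheral $\gamma$, arcs are geodesics between lifts of the puncture, and $\phi$ is measured along a horocycle. There is only one side, and we put $m(\gamma)=\infty$.

\begin{lemma}\label{surgery}
\begin{enumerate}
\item[(a)] If $a,b$ are on the same side and their images meet $k$ times, their distance on that side is $O(1+k+|\phi(a)-\phi(b)|)$.
\item[(b)] For a curve $\gamma$, the group $\pi_1(\cA)$ is normally generated by cycles of bounded length and one further cycle. That cycle consists of $O(h)$ arbitrary edges and $O(m)$ edges of the form $(b,\gamma b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Hatcher's surgery \cite{Ha} in $\cA^l/\gamma$. Given an arc $a$ and a finite set of arcs, let $b$ be the one that $a$ meets first. Follow $a$ up to $b$, and then follow $b$ to one of its ends. The new arc is disjoint from $b$ and from all arcs of the set disjoint from $b$, and it meets $a$ fewer times than $b$ does. Repeating this bounds the distance in the quotient by $k+1$, and contracts every cycle across triangles.

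Paths lift with $\phi$ changing by at most 1 per step, which gives (a). The lifts of a set of disjoint arcs span a strip in which cycles contract across triangles, so cycles in $\cA^l$ and $\cA^r$ contract as well. Consecutive crossing edges of $\nu_+$ lie on a cycle of length at most 4, and likewise for $\nu_-$. The remaining generator runs from $a_-$ to a translate of $a_+$, crosses to the right, runs to $b_-$, and crosses back.
\end{proof}

\begin{lemma}\label{goodcross}
Suppose the curve $c$ crosses $\gamma$, and $i(c,\mu)\le2Q_0\,i(\gamma,\mu)$ for $\mu=\mu_+$ or $\mu_-$. Then each crossing $(a',b')$ of $c$ is within $O(Q_0)$, on both sides, of a crossing $(a,b)$ of $\mu$.
\end{lemma}

\begin{proof}
For $z\in\mu\cap\gamma$, count the points of $c$ on the two segments of $\mu\setminus\gamma$ ending at $z$. The average over $z$ is $2i(c,\mu)/i(\gamma,\mu)\le4Q_0$. Take $z$ with count at most $4Q_0$, lifted within one period of the given crossing of $c$, and let $(a,b)$ be its crossing.

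The images of $a$ and $a'$ meet at most $4Q_0$ times. If $|\phi(a)-\phi(a')|=k$, then $k-O(1)$ translates under $\gamma$ of the segment of $c$ start on one side of the segment of $\mu$ and end on the other. So $k=O(Q_0)$. Apply Lemma \ref{surgery}(a), and argue in the same way on the right.
\end{proof}

\subsection{The model metric}\label{metric}
Three seams cut each pair of pants into two hexagons. Let $V$ be the set of lifts of hexagons of the pairs of pants that occur in the $B_i$. Each $x\in V$ abuts three lifted curves, possibly peripheral. If $x$ abuts $\tg$, the arc of the pair of pants from that boundary component to itself has exactly one lift starting in $x$. We denote this vertex of $\cA(\tg)$ by $x$ as well.

We define $d_\nu$ to be the supremum of all pseudometrics $d$ on $V$ satisfying the following conditions.
\begin{itemize}
\item[(M1)] If $x,y$ share a seam, then $d(x,y)\le1$.
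\item[(M2)] If $x,y$ abut $\tg$ and $D=d_{\cA}(x,y)$, then $d(x,y)\le\log(2+D)+D/m(\gamma)$.
\item[(M3)] If $g,h\in G$ do not commute, and each moves both $x$ and $y$ at most $D$, then $d(x,y)\le C_0(1+D)$.
\end{itemize}
The supremum is finite by (M1) and (M2), is $G$-invariant, and again satisfies all three conditions.

\begin{lemma}\label{block}
Let $B_i,B_{i+1}$ differ by a move in the subsurface $W$, and give $W$ a fixed metric depending only on the type of the move. Suppose two hexagons of these decompositions lie at bounded distance in a lift of $W$ and abut the same $\tg$. Then their distance in $\cA(\tg)$ is $O(1)$ if they lie on the same side of $\tg$, and $O(Q_0)$ otherwise.
\end{lemma}

\begin{proof}
There are finitely many configurations, so Lemma \ref{surgery}(a) settles the first case. In the second, $\gamma$ is one of the two curves exchanged by the move. The hexagons are then within $O(1)$ of a crossing of the other curve. Apply \eqref{type} and Lemma \ref{goodcross}.
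\end{proof}

\section{Positions of arcs}\label{positions}

Let $\gamma$ be short, or satisfy $\ell(\gamma)\le\PP$. For an arc $a$ from $\tg$ to $\tg'$, choose equivariantly a point $p(a)\in\partial T(\tg)$ in the projection of $T(\tg')$.

\begin{lemma}\label{position}
If $a,b$ are adjacent in $\cA$, then $|p(a)-p(b)|\le\PP$.
\end{lemma}

\begin{proof}
\emph{Arcs on the same side.} Take a pleated surface realizing $\gamma$ and the leaves $l_a,l_b$ obtained by spinning $a$ and $b$. The geodesic $f(l_a)$ runs from a fixed point of the stabilizer of $\tg'$ to a fixed point of $\gamma$. When $\gamma$ is not peripheral, its distance $s$ from the axis satisfies $s'=-\tanh s$, and so does the distance from $l_a$ to $\tg$. The leaf $l_b$ lies between $\gamma^{-1}l_a$ and $\gamma l_a$.

Suppose $\gamma$ is short, and let $z_a$ be the point where $l_a$ enters the $\ep$-collar. Then $f(z_a)$ lies in $T$ at depth $O(\log n)$. The geodesic $f(l_a)$ enters $T$ within $O(1)$ of $p(a)$ and then gains depth at a definite rate. So $d(p(a),f(z_a))=O(\log n)$. Since $d(z_a,z_b)=O(1)$, Lemma \ref{tubes}(c) gives the bound.

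Suppose $\gamma$ is not short, and let $z_a\in l_a$ be at distance 1 from $\tg$. Then $d(z_a,z_b)=O(1+\ell)$. The geodesic $f(l_a)$ comes within 1 of the axis at a point that is $O(1+\ell)$ from $p(a)$. It suffices to bound the length of the segment $J\subset l_a$ from there to $z_a$.

The axis contains an $\ep_1$-thick point $y$, since it either meets the $\ep$-thick part or is the core of a Margulis tube. If $J$ is longer than a suitable $\PP$, it contains points $z_j$ with $d(f(z_j),\gamma^jy)\le\ep_1/10$ for more than $\PP$ values of $j$. These points are $\ep_1/2$-thick. So $d(gz_i,z_j)\le\ep_1/10$ for some $i\ne j$ and $g\in G$. Then $\gamma^{-j}g\gamma^i$ moves $y$ less than $\ep_1$, so $g=\gamma^{j-i}$. The distances from $z_i$ and $z_j$ to $\tg$ therefore differ by at most $\ep_1/10$. But $d(z_i,z_j)\ge4\ep_1/5$, and along $J$ the distance to $\tg$ decreases at rate at least $\tanh1$. This is a contradiction.

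\emph{Crossing edges.} By (E2) there is a curve $\alpha$ which has $(a,b)$ as a crossing and satisfies $\ell(\alpha)<i(\alpha,\gamma)$. By the first part, all crossings of $\alpha$ have the same value of $|p(a)-p(b)|$ up to an error $\PP$. Suppose this value exceeds a suitable $\PP$. Let $T_j$, $j\in\mathbb Z$, be the sets $T$ of the successive lifts of $\gamma$ crossed by a lift of $\alpha$. The projections of $T_{j-1}$ and $T_{j+1}$ to $T_j$ are then at distance at least $C(1+\ell(\gamma))$ in $\HH$, with $C$ as large as we wish.

Take $y_j$ in the projection of $T_{j-1}$ to $T_j$. By (P1), the geodesic $[y_{j-1},y_{j+1}]$ passes within $O(1+\ell(\gamma))$ of $y_j$, while $d(y_j,y_{j+1})$ is much larger than this. The local-to-global principle gives $d(y_0,y_k)\ge k$. Hence $\ell(\alpha)\ge i(\alpha,\gamma)$, a contradiction.
\end{proof}

\section{Upper length bounds}\label{upper}

In this section $c$ is a curve that is $Q_0$-good at some time.

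\begin{lemma}[Tube penetration]\label{penetration}
If $A_1$ is large enough and $f:\Sigma\to N$ realizes $c$, then every curve crossing $c$ has length at least $\ep_1$ in $\Sigma$.
\end{lemma}

\begin{proof}
Otherwise some short curve $\delta$ crosses $c$ and has $\Sigma$-length less than $\ep_1$. A lift of $c$ meets three successive lifts of $\delta$, with tubes $T_{-1},T_0,T_1$. By Lemma \ref{tubes}(a), its image is a geodesic that passes through these tubes in order, reaching depth at least $\frac12A_1\log n-O(\log n)$ in each.

It enters and leaves $T_0$ within $O(1)$ of $p(a)$ and $p(b)$, where $(a,b)$ is the corresponding crossing of $c$. By \eqref{type} and Lemmas \ref{goodcross} and \ref{position}, $|p(a)-p(b)|\le\PP$, with an exponent independent of $A_1$. By (H) the depth is $O(\log n)$, again independently of $A_1$. This is impossible for large $A_1$.
\end{proof}

We now fix $A_1$.

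\begin{lemma}[Efficiency]\label{efficiency}
Let $\alpha$ be a curve with $k=i(\alpha,c)>0$. Let $f:\Sigma\to N$ realize $c$ and the leaves obtained by spinning the segments of $\alpha\setminus c$. For $\eta\ge1/\PP$, the part of the $\Sigma$-geodesic $\alpha$ whose image is $\eta$-thick has length at most $\ell(\alpha)+\PP k$.
\end{lemma}

\begin{proof}
We may assume $\eta\le\ep$. Let $\theta=\eta/100$, and parametrize a lift $\tilde\alpha$ by arclength. All counts below are per period.

\emph{Step 1: a polygon.} Each segment of $\tilde\alpha$ between lifts of $c$ forms a quadrilateral with two rays in these lifts and a spun leaf. So $\tilde\alpha$ divides into $O(k)$ segments of two kinds. Along a \emph{straight} segment, $\tilde\alpha(s)$ is within $\theta$ of $l(s)$ for a unit speed leaf $l$. The other segments have length $O(\log n)$. Let $\beta$ be the $\alpha$-invariant polygon in $\HH$ that equals $f\circ l$ on the straight segments and is geodesic in between.

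\emph{Step 2: pairing its points.} Use the upper half-space with $\infty$ the attracting fixed point of $\alpha$, and write $\beta=(\zeta,e^u)$. Cut $\beta$ into $O(k)$ pieces on which $u$ is monotone. On each piece $\int e^{-u}|d\zeta|\le\pi$. So length and variation of $u$ differ by $O(k)$ in total, and we may measure subsets of $\beta$ by $|du|$.

For each level $u_0$, pair the endpoints $s<s'$ of each bounded component of $\{u<u_0\}$. Only the first passage through a generic level is unpaired, and these points have measure $\ell(\alpha)$. For a pair,
\[ d(\beta(s),\beta(s'))\le e^{-u_0}\int_s^{s'}|d\zeta| .\]
Summing over pairs and integrating in $u_0$ gives at most $\int e^{-u}|d\zeta|=O(k)$. So the pairs at distance more than $\theta$ have measure $O(k/\theta)$.

The two pieces containing $s$ and $s'$ are determined by the set of break points in $(s,s')$. These sets are nonempty, and any two are nested or disjoint. Hence only $O(k)$ pairs of pieces occur. It remains to show that, for two given straight pieces, the pairs that are $\theta$-close and thick have measure at most $\PP$.

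\emph{Step 3: recurrence.} If not, there are many such pairs $(s_i,s_i')$ whose levels increase by at least 1 with $i$. Then $s_i$ decreases and $s_i'$ increases, each by at least 1. The unit tangent bundle of the $\eta/2$-thick part of $\Sigma$ is covered by $\PP$ sets of diameter $\theta$. So there are $i<j$ and $g,g'\in G$ such that $g$ takes $\tilde\alpha'(s_i)$ within $\theta$ of $\tilde\alpha'(s_j)$, and $g'$ takes $\tilde\alpha'(s_i')$ within $\theta$ of $\tilde\alpha'(s_j')$. Then $g^{-1}g'$ moves $\beta(s_i)$ less than $\eta/2$, so $g=g'$.

Identify $\tilde\alpha$ with the imaginary axis in $\mathbb H^2$, and regard $g$ as a matrix. The two conditions give
\[ |g_{11}|=(1+O(\theta))\,e^{(s_j-s_i)/2}<1,\qquad |g_{11}|=(1+O(\theta))\,e^{(s_j'-s_i')/2}>1, \]
a contradiction.
\end{proof}

\begin{theorem}[Upper bounds]\label{apriori}
We have $\ell(c)\le\PP$.
\end{theorem}

\begin{proof}
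Assume $c$ is not short. By Lemma \ref{penetration}, $c$ is $\ep_1$-thick in any pleated surface realizing it. So its geodesic in $N$ is $\eta$-thick for some $\eta=1/\PP$. Put $\theta=\eta/100$ and $\tau=1/(10Q_0)$.

Take curves $\alpha_\pm$ projectively close to $\mu_\pm$, with $k_\pm=i(\alpha_\pm,c)$ large and $\ell(\alpha_\pm)\le k_\pm$. Let $\Sigma_\pm$ be the surfaces of Lemma \ref{efficiency}. Both contain $c$, with the arclength parameter of its geodesic in $N$.

Cover the tangent vectors of $c$ in $\Sigma_\pm$ by $\PP$ sets of diameter $\theta$, each lying over a $\theta$-disk. By Lemma \ref{efficiency}, at most $\PP k_\pm$ strands of $\alpha_\pm$ meet such a disk. By walking around the tree dual to these strands, divide the disk into $\PP$ parts, within each of which any two points are separated by at most $\tau k_\pm$ strands. Also divide $c$ into $\PP$ intervals, each meeting $\alpha_+$ at most $\tau k_+$ times and $\alpha_-$ at most $\tau k_-$ times.

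If $\ell(c)$ exceeds a suitable $\PP$, there are integers $1\le s<s'\le\ell(c)$ for which $c(s)$ and $c(s')$ lie in the same set, the same part and the same interval, for both signs. Close up $c[s,s']$ inside the disk of $\Sigma_\pm$, obtaining $g_\pm\in G$. Both elements take the point $\tilde c(s)$ of $\HH$ within $O(\theta)$ of $\tilde c(s')$. Hence $g_+=g_-=:g$, and
\[ i(g,\alpha_\pm)\le2\tau\,i(c,\alpha_\pm). \]

In $\tilde\Sigma_+$ the lines $\tilde c$ and $g\tilde c$ are distinct, since $1\le s'-s\le\ell(c)-1$. They are disjoint and pass close to each other with the same orientation. So $g$ or $g^{-1}$ maps a half-plane bounded by $\tilde c$ strictly into itself, and $i(g,c)>0$.

Now let $\alpha_\pm$ tend to $\mu_\pm$. The element $g$ moves $\tilde c(0)\in\HH$ at most $3\ell(c)$, so it is constant along a subsequence. Thus $\|g\|_t\le2\tau\|c\|_t$ for all $t$. Lemma \ref{simple} gives a curve $\delta$ crossing $c$ with $\|\delta\|_t\le8\tau\|c\|_t$. This contradicts goodness.
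\end{proof}

This proves part (1) of the Model Theorem.

\section{Counting arcs}\label{counting}

Let $\Sigma_i$ be the pleated surface realizing $B_i$ and its spun seams. Its restriction to a pair of pants depends only on that pair of pants. By Lemma \ref{penetration}, its $\ep_1$-thin part lies in the cusps and the collars of short curves of $B_i$. By Theorem \ref{apriori}, the $\ep_1$-thick part of each hexagon has diameter at most $\PP$. Choose a point in it equivariantly, and let $F(x)$ be its image in $\HH$.

Suppose $x$ abuts $\tg$. Let $z_x$ be the point where the arc $x$ leaves the $\ep$-collar if $\gamma$ is short, and its foot otherwise. Between $z_x$ and the corresponding point at its other end, the arc is $\ep_1$-thick and has length at most $\PP$. By (P1) and (P2),
\begin{equation}\label{hexpos}
\text{the projection of $f(z_x)$ is within $\PP$ of $p(x)$ in $\partial T$.}
\end{equation}
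In particular $d(F(x),p(x))\le\PP$.

\begin{lemma}\label{packing}
Consider the hexagons that abut $\tg$ on a given side and have positions in a given unit ball of $\partial T$. They are covered by $\PP$ balls of radius $\PP$ in the arc graph of that side.
\end{lemma}

\begin{proof}
Let $x$ be such a hexagon, in $\Sigma_i$. Start from the $\ep$-collar of $\gamma$, or from $\gamma$ itself if it is not short. Expand it on the given side until it touches itself or the other side. By area this takes distance $O(\log n)$. We obtain an arc $a$ from $\tg$ to a lift $\tg'$ with $d(T(\tg),T(\tg'))=O(\log n)$.

Outside the collar, both $a$ and $x$ are $1/\PP$-thick and have length at most $\PP$. So their images meet at most $\PP$ times. By Lemma \ref{surgery}(a), a translate of $a$ is within $\PP$ of $x$. By Lemma \ref{position}, its position is within $\PP$ of the given ball.

It remains to count such arcs. Since $\partial T$ is flat, the sets $T(\tg')$ all meet a region of $\HH$ covered by $\PP$ unit balls. If $\gamma$ is short, these sets are disjoint and have radius at least 1, so boundedly many meet each ball. Otherwise $\gamma$ is $1/\PP$-thick and has length at most $\PP$, so at most $\PP$ of its lifts meet each ball.
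\end{proof}

\begin{proposition}\label{meridianupper}
Every curve satisfies $h\le\PP(1+\Im\omega)$ and $m\le\PP(1+|\omega|)$. If $\ell(\gamma)\ge1/\PP$ and $x,y\in V$ abut $\tg$, then
\begin{equation}\label{smalltube}
d_{\cA}(x,y)\le\PP\,(1+d(Fx,Fy)).
\end{equation}
\end{proposition}

\begin{proof}
Consider a maximal interval of indices $i$ with $\gamma\in B_i$. By Lemma \ref{block}, the hexagons on each side of $\tg$ during this interval form a $\PP$-connected set. The quotient $\partial T/\gamma$ is covered by $\PP(1+\Im\omega)$ unit balls. By Lemma \ref{packing}, the set has diameter at most $\PP(1+\Im\omega)$ modulo $\gamma$. The curves that cross $\gamma$ just before and just after the interval have crossings close to these hexagons. By \eqref{type} and Lemma \ref{goodcross}, they are also close to crossings of $\nu_-$ or $\nu_+$.

Choose $i$ with $t_\gamma\in[t_i,t_{i+1}]$. If $\gamma\notin B_i$, some curve of $B_i$ crosses $\gamma$ and satisfies \eqref{type} for both signs. Then $m=O(Q_0)$. If $\gamma\in B_i$, the maximal interval containing $i$ begins near $\nu_-$ and ends near $\nu_+$. This gives the bound on $h$.

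In the second case there is a path of length $O(h)$ from $b_-$, through $a_-$ and translates of $a_+$ and $b_+$, to some $\gamma^jb_-$ with $|j|\ge m-O(h)$. By Lemma \ref{position}, $|\gamma^jp(b_-)-p(b_-)|\le\PP h$. If $\gamma$ is not short, this gives $|j|\le\PP$. If $\gamma$ is short, Lemma \ref{tubes}(b) gives an integer $k$ with
\[ |j-k\omega|\le\PP h\le\PP\Im\omega .\]
Imaginary parts show that $|k|\le\PP$, and so $|j|\le\PP|\omega|$.

Finally suppose $\ell(\gamma)\ge1/\PP$, so that $|\omega|\le\PP$. By the above, all hexagons abutting $\tg$ lie in a set of diameter at most $\PP$ in $\cA/\gamma$. Choose $j$ with $d_{\cA}(x,\gamma^jy)\le\PP$. Projecting to the axis gives $|j|\ell(\gamma)\le\PP+d(Fx,Fy)$. This proves \eqref{smalltube}.
\end{proof}

\begin{proposition}\label{lipschitz}
We have $d(Fx,Fy)\le\PP\,d_\nu(x,y)$.
\end{proposition}

\begin{proof}
It suffices to check (M1)--(M3) for the pseudometric $d(Fx,Fy)/K$, with a suitable $K=\PP$. Condition (M1) holds by the diameter bound for hexagons, and (M3) by Lemma \ref{disp}(c). In (M2) we have $|p(x)-p(y)|\le\PP D$. If $\gamma$ is short, apply Lemma \ref{tubes}(c) and $m\le\PP|\omega|$. Otherwise use $m\le\PP$.
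\end{proof}

\section{The Lipschitz model map}\label{map}

Following \cite[\S8]{Min}, take a standard block for each elementary move. This is $W\times[-1,1]$ with trenches removed along the old curve at the bottom and the new curve at the top. Glue the blocks along pairs of pants in the order given by the path. Their union $M_0$ embeds in $M_\nu=\operatorname{int}(S)\times\mathbb R$. The complement consists of one tube for each peripheral curve, and one for each maximal interval of indices in which a curve is present. There are two types of block, each with a fixed metric. Triangulate them so that all gluings are simplicial.

Let $\ep_2=n^{-A_2}$, with $A_2\gg A_1$ to be fixed shortly. Call $\gamma$ \emph{very short} if it is peripheral or $\ell(\gamma)<\ep_2$. Let $T'(\tg)$ be the set of points moved at most $\ep_2$ by $\gamma$ if $\gamma$ is very short, and the axis otherwise. Truncate each hexagon by removing the $\ep_2$-thin part. Its side along $\tg$ then maps into $T'(\tg)$.

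\subsubsection*{Step 1: vertices}
Assign equivariantly to each vertex $v$ of $\tilde M_0$ a hexagon $x(v)$ of its block, at bounded distance from $v$. If $v$ lies in a gluing surface, choose a hexagon containing $v$. Let $\Phi(v)$ be a point in the image of the truncated hexagon. If $v$ lies on a tube with core $\tg$, choose $x(v)$ to abut $\tg$, and choose $\Phi(v)\in T'(\tg)$.

\subsubsection*{Step 2: simplices and tubes}
Extend $\Phi$ over simplices by iterated geodesic coning. The boundary of each tube maps into the convex set $T'$. So we can extend $\Phi$ over the tube with image in $T'$, flowing out the cusp in the peripheral case.

\subsubsection*{Step 3: locating the image}
For each edge, join the hexagons of its endpoints by a chain of boundedly many nearby hexagons of its block. We require consecutive ones to share a seam or abut a common lifted curve, and we keep the chain in a gluing surface if the edge lies in one. For a simplex $\sigma$, let $X(\sigma)$ be the union of the chains of its edges and the hexagons of its vertices.

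The endpoints of the image of an edge are joined by a path through the images of the truncated hexagons of its chain. At a common curve, two consecutive hexagons have positions within $\PP$, by Lemmas \ref{block} and \ref{position}, with an exponent independent of $A_2$. If the curve is not very short, we pass from one hexagon to the next along its axis. If it is very short and $A_2$ is large, then $|\omega|$ exceeds this $\PP$. In that case \eqref{hexpos} and Lemma \ref{tubes}(c) let us jump a distance $O(\log n)$.

The path has length $\PP+O(A_2\log n)$. So $\Phi$ is $\PP$-Lipschitz on each block. A geodesic simplex lies within $O(1)$ of its edges, so (H) gives the following.
\begin{itemize}
\item[($*$)] The set $\Phi(\sigma)$ lies within $R_2$ of the union of the images of the truncated hexagons in $X(\sigma)$ and of the axis segments just used. Here $R_2=O(\log n+\log A_2)$, with a constant independent of $A_2$.
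\end{itemize}

Let $R_1=O(\log n)$ bound the depth of images of $\ep_1$-thick points of pleated surfaces, and put $R_3=R_1+R_2+2$. By Lemma \ref{tubes}(a) we can fix $A_2$ so that $T'(\tg)$ has depth greater than $R_3+2$ for every very short $\gamma$. For such $\gamma$, the \emph{deep tube} $T^*(\tg)$ is the set of points of depth greater than $R_3$.

\subsubsection*{Step 4: degree}
Each curve occurs in finitely many blocks and tubes, and each point of their images lies on a loop of bounded length homotopic to that curve. So $\Phi$ is proper. Fix a curve $\gamma$. For large $i$, some $c_i\in B_i$ crosses $\gamma$ and satisfies \eqref{type}. The $c_i$ leave every finite set, so their projective limits have zero intersection with $\mu_+$. By (E1) their geodesics exit the positive end. The negative end is treated in the same way. Thus $\Phi$ is a proper homotopy equivalence that preserves the order of the ends, and it has degree 1.

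\section{Lower bounds}\label{lower}

The lift $\Phi:\tilde M_\nu\to\HH$ is proper of degree 1. Let $O\subset\HH$ be open and connected. Each component of $\Phi^{-1}(O)$ maps properly to $O$, and their degrees add up to 1. A component $O'$ of nonzero degree maps onto $O$, and the image of $\pi_1(O')$ has finite index in $\pi_1(O)$. We call $O'$ a \emph{sheet} over $O$.

\subsection{Comparing meridians}

\begin{lemma}\label{tubelift}
Let $\gamma$ be very short, and $q,q'\in\partial T(\tg)$. There are $u,u'\in V$ abutting $\tg$, with positions within $\PP$ of $q,q'$, such that $d_{\cA}(u,u')\le\PP(1+|q-q'|)$. If $\gamma$ is not peripheral, then $|\omega|\le\PP m$ and $\Im\omega\le\PP h$.
\end{lemma}

\begin{proof}
Suppose $\Phi(w)$ has depth within 1 of $R_3$ in $T(\tg)$. Then $w$ is not in a tube, since the sets $T'$ avoid such points. Let $\sigma$ be the smallest simplex containing $w$. By ($*$), $\Phi(w)$ is within $R_2$ of a point of depth greater than $R_1$. This point must be the image of a point in the collar of $\tg$, in some hexagon $u(w)\in X(\sigma)$. So $u(w)$ abuts $\tg$. By \eqref{hexpos} and Lemma \ref{tubes}(c), its position is within $\PP$ of the projection of $\Phi(w)$. If $w'$ is close to $w$, then $u(w)$ and $u(w')$ lie in $X(\sigma')$ for a single simplex $\sigma'$. By Lemma \ref{block} they are within $\PP$ in $\cA$.

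Push a shortest path from $q$ to $q'$ radially to depth $R_3$, and take a sheet $O'$ over its 1-neighborhood. The set $u(O')$ is $\PP$-connected. By Lemma \ref{packing} it is covered by $\PP(1+|q-q'|)$ balls of radius $\PP$. This proves the first claim.

For the second we may assume that $|\omega|$ exceeds a suitable $\PP$. Extend $p$ over the edges of $\cA$ by shortest paths in $\partial T$. A sheet over the 1-neighborhood of a meridian at depth $R_3$ contains a loop whose image winds around the axis. Applying $u$ to this loop gives a cycle in $\cA$ whose $p$-image is essential in $\partial T$.

Cycles of bounded length have null-homotopic images. So the last cycle of Lemma \ref{surgery}(b) has essential image. Its length is $O(m)$, which gives $|\omega|\le\PP m$. In the coordinate of Lemma \ref{tubes}(b), its edges $(b,\gamma b)$ do not change the imaginary part, and each of its $O(h)$ other edges changes it by at most $\PP$. Hence $\Im\omega\le\PP h$.
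\end{proof}

\begin{proof}[Proof of the Polynomial Short Curve Theorem]
If $\gamma$ is not very short, then $\ell\ge1/\PP$ and $1\le h\le m\le\PP$ by Proposition \ref{meridianupper}. If it is very short, that proposition and Lemmas \ref{tubes}(b) and \ref{tubelift} show that $h/\Im\omega$ and $m/|\omega|$ lie between $1/\PP$ and $\PP$. Now use $\ell=2\pi\Im\omega/|\omega|^2$.
\end{proof}

\begin{proof}[Proof of part (2) of the Model Theorem]
By ($*$), the blocks map to depth $O(\log n)$. If $m(\gamma)\ge K$ with $K$ a large enough power of $n$, then $\gamma$ is very short and its axis lies much deeper than this. For these curves and the peripheral ones, compose $\Phi|_{M_0}$ with the radial retraction of $T^*$, minus any axis, onto $\partial T^*$. The retraction is $\PP$-Lipschitz at depth $O(\log n)$. Extend again over the corresponding tubes with image in $\overline{T^*}$. The other tubes are unaffected, and the new map is properly homotopic to $\Phi$.
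\end{proof}

In what follows, $\Phi$ is the original map of \S\ref{map}.

\subsection{Paths outside the deep tubes}
Say that $x\in V$ \emph{sees} $y\in\HH$ if two noncommuting elements move $y$ by $O(\log n)$ and move $x$ by at most $\PP$ in $d_\nu$. The constants are those produced by the next lemma. By Lemma \ref{disp}(b), only $\PP$ pairs of elements can occur for the points $y$ of a unit ball. So (M3) gives the following.
\begin{itemize}
\item[($**$)] The hexagons that see some point of a given unit ball are covered by $\PP$ balls of radius $\PP$ in $d_\nu$.
\end{itemize}

\begin{lemma}\label{labels}
To each $w$ such that $\Phi(w)$ is within $1$ of the complement of the deep tubes, one can assign $x(w)\in V$ which sees $\Phi(w)$ and satisfies $d(F(x(w)),\Phi(w))\le\PP$. Moreover $d_\nu(x(w),x(w'))\le\PP$ whenever $w'$ is close enough to $w$.
\end{lemma}

\begin{proof}
If $w\in\tilde M_0$, let $x(w)$ be the hexagon of a vertex of the smallest simplex containing $w$. Otherwise $w$ lies in a tube whose core is not very short, and $\Phi(w)$ lies on its axis. In that case let $x(w)$ be a hexagon abutting the core whose image contains $\Phi(w)$. The last assertion follows from (M1), (M2), Lemma \ref{block} and \eqref{smalltube}.

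By ($*$) and \eqref{smalltube}, $\Phi(w)$ is within $R_2$ of $f(z)$, where $z\in\tilde\Sigma_i$ lies in a truncated hexagon $x$ with $d_\nu(x,x(w))\le\PP$. By Lemma \ref{disp}(a), two noncommuting elements move $z$, and hence $\Phi(w)$, by $O(\log n)$. Let $g$ be either of them.

The segment $[z,gz]$ is $1/\PP$-thick. The curves and seams of $B_i$ have total length at most $\PP$ in that thick part. So the segment passes through at most $\PP$ hexagons. Two consecutive ones either share a seam, or meet along a curve of length at least $1/\PP$. In the latter case they are within $\PP$ in $d_\nu$, by \eqref{smalltube} and (M2). Hence $d_\nu(x,gx)\le\PP$, and so $x(w)$ sees $\Phi(w)$.
\end{proof}

\begin{lemma}\label{thickpath}
If $F(x)$ and $F(x')$ are joined by a path of length $R$ outside the deep tubes, then $d_\nu(x,x')\le\PP(1+R)$.
\end{lemma}

\begin{proof}
The group of the pair of pants containing $x$ has two generators $a,b$ that move $x$ at most 2. They are represented by loops at $F(x)$ of length at most $\PP$ outside the deep tubes. Let $J=\PP$ exceed the number of balls in ($**$). Let $\beta$ be the union of the given path, the paths that follow these loops from $F(x)$ to $a^JF(x)$ and to $b^JF(x)$, and the two analogous paths at $F(x')$.

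Take a sheet $O'$ over the 1-neighborhood of $\beta$, and put $X=\{x(w):w\in O'\}$. By Lemma \ref{labels} and ($**$), $X$ has diameter at most $\PP(1+R)$.

For $0\le j\le J$, some $x_j\in X$ sees $a^jF(x)$. Then $a^{-j}x_j$ sees $F(x)$. By ($**$) there are $i<j$ with $d_\nu(a^{-i}x_i,a^{-j}x_j)\le\PP$. So $a^{j-i}$ moves every point of $X$ at most $\PP(1+R)$. The same holds for some power $b^k$ with $1\le k\le J$. These two powers do not commute, and they move $x$ at most $2J$. By (M3), $x$ is within $\PP(1+R)$ of $X$. The same argument applies to $x'$.
\end{proof}

\begin{proof}[Proof of part (3) of the Model Theorem]
The upper bound is Proposition \ref{lipschitz}. Since $\Phi$ is onto, Lemma \ref{labels} shows that $F(V)$ is $\PP$-dense outside the deep tubes, and hence in the $\ep$-thick part.

For the lower bound, let $x,x'\in V$. The deep tubes are convex and at least 1 apart. So the geodesic $[Fx,Fx']$ meets at most $1+d(Fx,Fx')$ of them, each in a segment. Let $[y,y']$ be such a segment, and let $q,q'$ be the projections of its ends to $\partial T$. Take $u,u'$ as in Lemma \ref{tubelift}. By (M2), the bound $|\omega|\le\PP m$ and Lemma \ref{tubes}(c),
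\[ d_\nu(u,u')\le\PP\,(1+d(q,q'))\le\PP\,(1+d(y,y')). \]

By \eqref{hexpos}, $F(u)$ is joined to $y$ by a path of length at most $\PP$ outside the deep tubes. It runs through the hexagon to $f(z_u)$, out to $\partial T$, along $\partial T$ to $q$, and in to $y$. Likewise $F(u')$ is joined to $y'$. Apply Lemma \ref{thickpath} to the remaining pieces of the geodesic, extended by these paths, and add the estimates. We obtain
\[ d_\nu(x,x')\le\PP\,(1+d(Fx,Fx')).\qedhere \]
\end{proof}

\begin{thebibliography}{BCM}
\bibitem[APT]{APT} T. Aougab, P. Patel and S. J. Taylor, \emph{Covers of surfaces, Kleinian groups, and the curve complex}, arXiv:1810.12953.
\bibitem[Bo]{Bo} B. H. Bowditch, \emph{The ending lamination theorem}, preprint, University of Warwick.
\bibitem[Br]{Br} J. F. Brock, \emph{Continuity of Thurston's length function}, Geom. Funct. Anal. 10 (2000), 741--797.
\bibitem[BCM]{BCM} J. F. Brock, R. D. Canary and Y. N. Minsky, \emph{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. 176 (2012), 1--149.
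\bibitem[CEG]{CEG} R. D. Canary, D. B. A. Epstein and P. Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111 (1987), 3--92.
\bibitem[FS]{FS} D. Futer and S. Schleimer, \emph{Cusp geometry of fibered 3-manifolds}, arXiv:1108.5748.
\bibitem[Ha]{Ha} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991), 189--194.
\bibitem[HT]{HT} A. Hatcher and W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology 19 (1980), 221--237.
\bibitem[Min]{Min} Y. N. Minsky, \emph{The classification of Kleinian surface groups, I: Models and bounds}, Ann. of Math. 171 (2010), 1--107.
\bibitem[Re]{Re} M. Rees, \emph{The Ending Laminations Theorem direct from Teichm\"uller geodesics}, arXiv:math/0404007.
\bibitem[So]{So} T. Soma, \emph{Geometric approach to Ending Lamination Conjecture}, arXiv:0801.4236.
\bibitem[Th]{Th} W. P. Thurston, \emph{Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle}, arXiv:math/9801045.
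\bibitem[Vi]{Vi} G. Viaggi, \emph{Effective length-projection bounds for hyperbolic 3-manifolds diffeomorphic to $S\times\mathbb R$}, arXiv:2504.06097.
\end{thebibliography}

\end{document}
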